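# Estimating Entropy of Quantum States in Limited Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many copies of a $d$-dimensional quantum state are needed to estimate its von Neumann entropy to $\pm\varepsilon$, when copies arrive one at a time and only $s$ qubits can be kept. With unlimited memory and constant $\varepsilon$, the answer is known to be $\Theta(d^2/\log^4 d)$. We prove that every algorithm attaining this rate needs $d^2/\mathrm{polylog}(d)$ qubits, nearly enough to store its whole input. For $\mathrm{poly}(\varepsilon^{-1}\log d)\le s\le d^{2-\Omega(1)}$, we show that the sample complexity is
$$\Theta\left(\min\left\{\frac{d^2}{\varepsilon\log s},\ \frac{d^2}{\varepsilon^2\log^3 s}\right\}\right).$$
We also give an estimator that uses $\tilde O(d^2/\varepsilon^2)$ copies and a constant number of words.

The lower bound expresses the evidence about the spectrum as a sum over cycles of matrix entries. A small memory can use a cycle effectively only when its entries arrive nearly in order.

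## 1 Introduction

**Streaming Estimation.** Acharya, Bhadane, Indyk and Sun [1] estimated the Shannon entropy of a $k$-ary distribution to constant error with $O(1)$ words and $O(k)$ samples, a factor $\log k$ above the optimum. They asked whether a sample-optimal estimator can run in polylogarithmic space, or at least in space $k^\alpha$ with $\alpha<1$. They also asked for space lower bounds. Lyu and Huang [3] recently answered these questions: polynomial space is necessary, and $k^\alpha$ bits suffice for every fixed $\alpha>0$.

**Quantum Estimation.** A distribution is a quantum state whose eigenbasis is known. When the eigenbasis is unknown too, we obtain the general form of the problem:

*Given independent copies of an unknown state $\rho$, estimate its entropy from as few copies as possible.*

The optimal estimator [6] measures all copies jointly. For a state of $m$ qubits, it holds about $4^m$ copies at once.

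**Streaming Algorithms for Quantum Estimation.** Quantum memory is scarce, so the questions of [1] matter even more for quantum data. We answer them, and the answer differs from the classical one. No polynomial saving in space is compatible with the optimal number of copies. However, one additional logarithmic factor in copies reduces the space to $d^\alpha$ for any fixed $\alpha>0$.

### 1.1 Problem Formulation

A state $\rho$ of a *qudit* is a positive semidefinite $d\times d$ matrix of trace one. Its eigenvalues are $\lambda_1,\dots,\lambda_d$, and its entropy is $S(\rho)=\sum_a\lambda_a\log(1/\lambda_a)$. Logarithms are natural. The letters $c,C$ denote positive absolute constants that may change between occurrences. Throughout, $\varepsilon\le 1/2$ and $d$ exceeds a large absolute constant.

**Memory Model and Space Complexity.** An *$s$-qubit algorithm* on $n$ copies has an initial $s$-qubit state $\sigma_0$ and channels $\Phi_1,\dots,\Phi_n$. It updates its memory by
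$$\sigma_t=\Phi_t(\sigma_{t-1}\otimes\rho),$$
and obtains its output by measuring $\sigma_n$. The channels and the measurement are arbitrary. Classical bits kept between steps count toward $s$. Following [1], a *word* is $\lceil\log_2(d/\varepsilon)\rceil$ qubits.

**Sample Complexity.** Let $N(d,\varepsilon,s)$ be the least $n$ for which some $s$-qubit algorithm estimates $S(\rho)$ to $\pm\varepsilon$ with probability at least $2/3$, for every $\rho$. We write $N(d,\varepsilon)$ when memory is unlimited.

### 1.2 Prior Work

**Entropy of Distributions.** The unrestricted sample complexity is $\Theta(k/(\varepsilon\log k)+\varepsilon^{-2}\log^2k)$; see [4]. The constant-space bound of [1] was improved to $k\varepsilon^{-2}\,\mathrm{polylog}(1/\varepsilon)$ in [2]. With $C\log(k/\varepsilon)\le s\le k$ bits, the complexity is $\Theta\big(k/(\varepsilon\log s)+(k/s+\log^2k)/\varepsilon^2\big)$ [3].

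**Entropy of Quantum States.** The plug-in estimator uses $O(d^2/\varepsilon^2)$ copies [5]. The upper bound of Chen, Gao and Wang [6] and the lower bound of Wang [7] give
$$N(d,\varepsilon)=\Theta\left(\frac{d^2}{\varepsilon\log^2d\,(1+\varepsilon\log^2d)}+\frac{\log^2d}{\varepsilon^2}\right).\tag{1}$$
A nearly quadratic lower bound was found independently in [8]. The sorted spectrum can also be learned to constant total variation error from $O(d^2/\log^4d)$ copies [9].

**Limited Quantum Memory.** Estimators based on density matrix exponentiation [10, 11] read one copy at a time. They use $\tilde O(d^2/\varepsilon^5)$ copies [12], or $\tilde O(\lambda^{-2}\varepsilon^{-2})$ copies for a spectral cutoff $\lambda$ [13]. The cutoff is about $\varepsilon/d$ in the worst case. The lower bounds of [14, 15, 16], for other tasks, leave classical memory free but concern $O(\log d)$ qubits of persistent memory. We know of no earlier lower bound on $N(d,\varepsilon,s)$ for memories of many qudits, beyond (1) and the classical bounds.

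### 1.3 Our Results and Techniques

We are guided by one question:

*How much of the stream must an optimal entropy estimator remember?*

Our main result is the following lower bound.

**Theorem 1.** *There are absolute constants $\varepsilon_0,C_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and $2\le s\le d^2/\log^{C_0}d$,*
$$N(d,\varepsilon,s)\ \ge\ c\,\frac{d^2\,\log\min\{s,\,d^2/s\}}{\varepsilon\log^2s\,(1+\varepsilon\log^2s)}.$$
*The same bound holds for estimating the sorted spectrum to total variation distance $\varepsilon$.*

**Theorem 2.** *For $(\varepsilon^{-1}\log d)^{120}\le s\le d^2$,*
$$N(d,\varepsilon,s)\ \le\ C\,\frac{d^2}{\varepsilon\log s\,(1+\varepsilon\log^2s)}.$$

**Corollary 3.** *Let $\varepsilon\le\varepsilon_0$.*

*(i) For each fixed $\delta>0$, Theorem 2 is tight up to a constant factor when $s\le d^{2-\delta}$.*

*(ii) If $\varepsilon\ge d^{-2}\log^4d$, every algorithm using $O(N(d,\varepsilon))$ copies needs $d^2/\log^{C_0}d$ qubits for all large $d$.*

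**Remark.** (1) At constant error, storing all the copies takes $O(d^2/\log^3d)$ qubits. So the space complexity of sample-optimal entropy estimation is $\tilde\Theta(d^2)$. By [9], the same holds for spectrum estimation. (2) Spectral properties can be estimated optimally from the outcome of weak Schur sampling; see [17]. Hence one-pass weak Schur sampling also needs $\tilde\Omega(d^2)$ qubits. (3) The bounds do not match for $s=d^{2-o(1)}$, and Theorem 2 does not cover very small $s$. The exponents $120$ and $C_0$ are not optimized.

**Table 1.** Copies and space for estimating $S(\rho)$.

| Algorithm | Copies | Space |
|---|---|---|
| Sample-optimal [6], constant $\varepsilon$ | $\Theta(d^2/\log^4d)$ | $\tilde O(d^2)$ qubits, necessary by Corollary 3 |
| Exponentiation [12] | $\tilde O(d^2/\varepsilon^5)$ | polylogarithmic |
| Algorithm 1 | $\tilde O(d^2/\varepsilon^2)$ | $O(1)$ words |
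| Algorithm 2, constant $\varepsilon$ | $O(d^2/\log^3s)$ | $s$ qubits |

**Probes.** The classical algorithm stores a symbol and counts its recurrences. We store a qudit, let it interact weakly with each arriving copy, and measure an interference signal. Many such probes can share one stream. This lets us use large signed weights, which reduce the bias.

**Cycles and Valleys.** The evidence separating two spectra with $\ell-1$ equal moments lies in products $\rho_{a_1a_2}\rho_{a_2a_3}\cdots\rho_{a_\ell a_1}$, with each factor supplied by a different copy. A joint measurement can exploit all $\ell!$ orders in which the factors arrive. Call a factor a *valley* if it arrives before both its neighbors. A valley must be remembered while it is still one of about $d^2$ equally plausible entries. We show that this costs a factor $(s/d^2)^{\Omega(1)}$ per valley. Only $C^\ell$ orders have $O(1)$ valleys. Losing a factor $\ell!$ in $n^\ell$ then costs a factor $\ell\approx\log s$ in $n$.

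Moment matching is standard for entropy [4, 7, 8]. Liu [18] expands derivatives along moment-preserving paths into cycles to prove single-copy lower bounds. Our treatment of the first valley is a quantum version of the Fisher information bound of Barnes, Han and Özgür [19]. The main new step is to make the losses multiply across valleys for an arbitrary quantum memory.

**Some Useful Tools.** For a state $\sigma$ with eigenvalues $\sigma_p$, and a matrix $Y$ written in its eigenbasis, put
$$\|Y\|_\sigma^2=\sum_{p,q}\frac{|Y_{pq}|^2}{\mathsf m(\sigma_p,\sigma_q)}.$$
We call this the *A-norm* if $\mathsf m$ is the arithmetic mean, and the *G-norm* if it is the geometric mean. The G-norm equals $\|\sigma^{-1/4}Y\sigma^{-1/4}\|_{\rm HS}$ and is multiplicative under tensor products. For singular $\sigma$ we restrict to its support, on which all our matrices will be supported.

**Lemma 4** (Petz [20]). *In both norms, $\|\Phi(Y)\|_{\Phi(\sigma)}\le\|Y\|_\sigma$ for every channel $\Phi$ and complex matrix $Y$. In particular, $|\mathrm{tr}(MY)|\le\|Y\|_\sigma$ when $0\preceq M\preceq I$.*

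**Lemma 5** (Tropp [21], by iterating Corollary 3.3 there). *For Hermitian matrices $A_i$ of dimension $2^s$ and independent standard Gaussians $\gamma_i$,*
$$\mathbb E\,\mathrm{tr}\exp\Big(\sum_i\gamma_iA_i-\tfrac12\sum_iA_i^2\Big)\le2^s.$$

**Lemma 6** (Eigenvalue sampling [10, 11]). *With $O(\delta^{-2}\eta^{-3})$ copies and $O(\log(d/\delta\eta))$ qubits, one can output a number in $[0,1]$ that, with probability $1-\eta$, is within $\delta$ of $\lambda_a$, where $a$ is drawn with probability $\lambda_a$.*

Lemma 6 is phase estimation with evolution time $t=O(1/\delta\eta)$, simulated to error $\eta$ with $O(t^2/\eta)$ copies.

**Outline.** Section 2 introduces probes and the constant-space algorithm. Section 3 proves Theorem 2. Section 4, which can be read independently, proves Theorem 1 and Corollary 3. Four lemmas are proved in the appendices.

## 2 A Building Block: One Probe in Constant Space

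A *probe* consists of a qudit and a control qubit that starts in $|+\rangle$. Controlled on that qubit, a unitary $R$ is applied to the probe's qudit and each of $T$ arriving copies. The control is then measured in the basis $|0\rangle\pm e^{-i\varphi}|1\rangle$, giving $X=\pm1$. If the qudit starts in the state $\sigma$, then
$$\mathbb EX=\mathrm{Re}(e^{i\varphi}H),\qquad H=\mathrm{tr}\big(\sigma\,[\mathrm{tr}_2(R(I\otimes\rho))]^{T}\big).$$
To *report with weight* $\xi\in\mathbb C$ means to take $\varphi=\arg\xi$ and output $|\xi|X$. The report has mean $\mathrm{Re}(\xi H)$.

We use two kinds of probe.

- A **Bell probe** starts in $I/d$ and uses $R=I-(1-z)\Pi$. Here $|z|=1$, and $\Pi$ projects onto $d^{-1/2}\sum_a|aa\rangle$. Writing $\bar\rho$ for the transpose of $\rho$, we have $\mathrm{tr}_2(\Pi(I\otimes\rho))=\bar\rho/d$. Thus
$$H=\frac1d\sum_a\big(1-(1-z)\lambda_a/d\big)^T.\tag{2}$$
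- A **swap probe** starts as a copy of $\rho$ and uses $R=(I+i\theta\,\mathsf{SWAP})/\sqrt{1+\theta^2}$ with $\theta$ real. Thus
$$H=(1+\theta^2)^{-T/2}\sum_a\lambda_a(1+i\theta\lambda_a)^T.\tag{3}$$

These interactions come from [22] and [10], respectively. Classical reweighting of exponentiation circuits also appears in [23].

**Theorem 7.** *Algorithm 1 estimates $S(\rho)$ to $\pm\varepsilon$ with probability at least $2/3$, using $O(1)$ words and $O(d^2\varepsilon^{-2}\log d\,\log(d/\varepsilon))$ copies.*

> **Algorithm 1: One probe**
> 1. Set $T_{\max}=\lceil d^2/\varepsilon\rceil$, $M=\lceil40d^2(2\log d+1)/\varepsilon^2\rceil$ and $Q=0$.
> 2. Repeat $M$ times: draw $T\ge2$ with probability $\frac1{T(T-1)}$. If $T\le T_{\max}$, run a Bell probe with $z=-1$ and $\varphi=0$ on $T$ copies, and increment $Q$ if $X=-1$.
> 3. Output $d^2Q/M-\log(ed/2)$.

**Memory Requirement.** The algorithm holds one qudit, one qubit, and a constant number of counters bounded by $\mathrm{poly}(d/\varepsilon)$.

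**Sample Complexity.** A round uses at most $1+\log T_{\max}$ copies in expectation. We abort at ten times the expected total, which happens with probability at most $1/10$.

*Bias Bound.* For $y\in[0,1]$,
$$\sum_{T\ge2}\frac{1-(1-y)^T}{T(T-1)}=y+y\log\frac1y.$$
This identity is used for Shannon entropy in [24, 3]. Apply it to $y=2\lambda_a/d$ and sum over $a$. With $q_T=\Pr(X=-1\mid T)\le1/2$, equation (2) gives
$$d^2\sum_{T\ge2}\frac{q_T}{T(T-1)}=S(\rho)+\log(ed/2).$$
The terms with $T>T_{\max}$ contribute at most $d^2/(2T_{\max})\le\varepsilon/2$.

*Concentration.* The count $Q$ is binomial, with success probability at most $(2\log d+1)/d^2$. The output therefore has variance at most $\varepsilon^2/40$. It deviates from its mean by more than $\varepsilon/2$ with probability at most $1/10$. This proves Theorem 7. ∎

## 3 Interval-based Algorithms with Many Probes

Put $B=s^{1/120}$, so that $\varepsilon^{-1}\log d\le B\le d^{1/60}$. Set
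$$u_0=d/B^4,\qquad U=10d/\varepsilon\le dB,\qquad w=\lceil B^{17}\rceil.$$
As in [1], large and small eigenvalues are treated separately. We split the scale $u\approx1/\lambda$ into the intervals $[0,u_0]$ and $[u_0,U]$.

**Entropy as an Integral over Scales.** A *kernel* is a $2$-Lipschitz function $\phi:[0,\infty)\to[0,1]$ with $\phi(0)=1$ and $\phi(x)\le1/x$. Given a kernel, define
$$f(\lambda)=\int_0^{u_0}\frac{\phi(u\lambda)-\phi(u)}u\,du,\qquad K(u)=\sum_a\lambda_a\phi(u\lambda_a).$$
Let $\bar K=\mathbb EK(u)$, where $\log u$ is uniform on $[\log u_0,\log U]$.

**Lemma 8.** $\big|S(\rho)-\sum_a\lambda_af(\lambda_a)-\bar K\log(U/u_0)\big|\le\varepsilon/5$.

*Proof.* Frullani's formula gives $\log(1/\lambda)=\int_0^\infty(\phi(u\lambda)-\phi(u))\,du/u$. The omitted terms are $\int_U^\infty K(u)\,du/u\le d/U$ and $\int_{u_0}^\infty\phi(u)\,du/u\le1/u_0$. Each is at most $\varepsilon/10$. ∎

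> **Algorithm 2: Two intervals**
> 1. Average $f$ over $C\varepsilon^{-2}\log^2d$ outputs of Lemma 6, with $\delta=c\varepsilon/u_0$ and $\eta=c\varepsilon/\log d$. Call the result $\hat S$.
> 2. Create $w$ probes with independent parameters, all as in Section 3.1 or all as in Section 3.2.
> 3. Pass each arriving copy through probes $1,\dots,w$ in turn. Let $\hat K$ be the mean of their final reports.
> 4. Output $\hat S+\hat K\log(U/u_0)$.

On $[0,1]$, the function $f$ is $2u_0$-Lipschitz and bounded by $2+\log d$. Step 1 therefore estimates $\sum_a\lambda_af(\lambda_a)$ to $\pm\varepsilon/3$ with probability $0.95$. It uses $O(u_0^2B^7)=O(d^2/B)$ copies, which is within the budget of Theorem 2.

We have $\log(U/u_0)\le5\log B$. By Chebyshev's inequality, it remains to ensure that
$$\mathbb E(\hat K-\bar K)^2=O(B^{-5}).\tag{4}$$

Both of our kernels are damped versions of
$$\kappa(x)=\frac{\sin^2\sqrt x}x=\sum_{j\ge0}a_jx^j,\qquad|a_j|=\frac{2^{2j+1}}{(2j+2)!}\le\frac1{j!\,(j+1)!}.$$
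We have $\kappa(x)=\int_{-1}^1(1-|t|)\cos(2t\sqrt x)\,dt$, so $|\kappa'|\le1/3$ on $[0,\infty)$. Hence $\kappa(x)e^{-x/A}$ and $\kappa(x)e^{-x^2/(2A^2)}$ are kernels for every $A\ge1$.

**Memory Requirements.** Each probe stores its random parameters to $O(\log d)$ bits. This rounding is negligible. With probability $1-o(1)$, all Gaussian parameters below are $O(\sqrt{\log d})$ and all Poisson parameters are at most twice their means. On that range, the gates and weights are $\mathrm{poly}(d)$-Lipschitz. The total space is $O(w\log d)\le s$.

### 3.1 Bell Probes: $O(d^2/(\varepsilon\log s))$ Copies

**Description.** Let $A=\log B$ and $\phi(x)=\kappa(x)e^{-x/A}$. Each probe draws $u$ as above and $z$ uniformly from the unit circle, and sets $\mu=u/A$. It acts on the first $T=\lceil d\mu\rceil$ copies of the shared stream and reports with weight
$$\xi=\frac d\mu\sum_{j\ge0}a_jA^j(j+1)!\,z^{-j-1}.$$
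Note that $|\xi|\le AB^4e^A\le B^6$. The stream has length $n=\lceil dU/A\rceil=O(d^2/(\varepsilon\log s))$, and $n\le d^2B$.

**Bias Bound.** Since $\mathbb E_z[z^{-j}e^{-(1-z)y}]=e^{-y}y^j/j!$,
$$\mathbb E_z\Big[\xi\cdot\frac1d\sum_ae^{-(1-z)\mu\lambda_a}\Big]=K(u).$$
Put $y=(1-z)\lambda_a/d$. Both $1-y$ and $e^{-y}$ have modulus at most one, and they differ by at most $|y|^2/2$. Thus $|(1-y)^T-e^{-d\mu y}|\le T|y|^2/2+|y|$, whose average over $a$ is $O(B/d)$. By (2), an isolated probe has mean report $\bar K+O(B^7/d)$.

**Concentration.** The probes disturb the copies they share. Appendix A shows that the effect is small.

**Lemma 9 (Interference Bound).** *Let $w\le c\sqrt d$ Bell probes with fixed parameters share $n$ copies. Every $\mathbb EX_i$, and every $\mathbb EX_iX_j$ with $i\ne j$, is within $O(w^2(1/d+n/d^3))$ of its value for probes run on independent streams.*

The left side of (4) is therefore at most $B^{12}/w+O(B^{13}w^2/d)=O(B^{-5})$.

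### 3.2 Swap Probes: $O(d^2/(\varepsilon^2\log^3s))$ Copies

**Description.** Define $A$ by $\frac32(4A)^{2/3}=\log B$, and let $\phi(x)=\kappa(x)e^{-x^2/(2A^2)}$. The shared stream has length $T\sim\mathrm{Poi}(n)$, where $n=8U^2/A^2$.

Each probe draws $u$, two standard Gaussians $\gamma,\gamma_0$, and $T_0\sim\mathrm{Poi}(8d)$. It sets $\beta=(u^2/A^2-d)^{1/2}$, which lies in $[u/(2A),\,u/A]$. It first acts on $T_0$ private copies with $\theta_0=\gamma_0/(8\sqrt d)$. It then acts on the shared stream with $\theta=\beta\gamma/n$. Its weight is
$$\xi=\chi(\gamma)\,(1+\theta^2)^{T/2}(1+\theta_0^2)^{T_0/2},\qquad\chi(\gamma)=\sum_ja_j(-iu/\beta)^j\,\mathrm{He}_j(\gamma),$$
where $\mathrm{He}_j$ are the probabilists' Hermite polynomials.

The expected number of copies is $n+O(wd)=O(d^2/(\varepsilon^2\log^3s))$. We abort at twenty times this number.

**Bias Bound.** We use $\mathbb E(1+i\theta\lambda)^T=e^{in\theta\lambda}$ and $\mathbb E[\mathrm{He}_j(\gamma)e^{iy\gamma}]=(iy)^je^{-y^2/2}$. By (3), applied to the two stages, the report $Z$ of an isolated probe satisfies
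$$\mathbb E[Z\mid u]=\sum_a\lambda_a\,\kappa(u\lambda_a)\,e^{-\beta^2\lambda_a^2/2}\,e^{-d\lambda_a^2/2}=K(u).$$

**Concentration.** Gaussian hypercontractivity gives $\|\mathrm{He}_j\|_4\le3^{j/2}\sqrt{j!}$. Therefore
$$\|\chi\|_4\le\sum_j\frac{(4A)^j}{j!^{3/2}}\le\Big(\sum_j\frac{(4A)^{2j/3}}{j!}\Big)^{3/2}=B.$$
Since $\mathbb E_T(1+\theta^2)^T=e^{n\theta^2}\le e^{\gamma^2/8}$, Cauchy–Schwarz yields
$$\mathbb E|\xi|^2\le B^2\,(\mathbb Ee^{\gamma^2/4})^{1/2}\,\mathbb Ee^{\gamma_0^2/8}\le2B^2.\tag{5}$$

**Lemma 10 (Covariance Bound).** *When these probes share a stream, each report has mean $\bar K$, and two distinct reports have covariance at most $B^2/\sqrt d$.*

The proof is in Appendix B. The left side of (4) is thus at most $2B^2/w+B^2/\sqrt d=O(B^{-5})$. Using the cheaper kind of probe proves Theorem 2. ∎

## 4 The Lower Bound

### 4.1 A Path of Spectra

Let $4\le\ell\le5\log d$. Partition $[d]$ into $\ell$ groups of sizes $r_1,\dots,r_\ell$. Consider a diagonal state with eigenvalue $x_i$ on group $i$, where $x_1<\dots<x_\ell$. Call it *regular* if, for some $x>0$ and all $i$,
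$$r_i\ge\frac d{4\ell^3},\qquad\frac{i^2}{20}\le\frac{x_i}x\le i^2.$$
Write $p_i=\prod_{j\ne i}(x_i-x_j)$. The following path is constructed in Appendix C.

**Lemma 11 (Hard Path).** *There is an absolute constant $c_1>0$ with the following property. For each $h\in[1,\ell^2]$ there is a smooth path of regular states, of duration at most $1$ and with fixed groups, along which*
$$r_i\dot x_i=\frac\alpha{p_i},\qquad0<\alpha\le d\Big(\frac{C\ell^2}{dh}\Big)^\ell,\qquad\prod_ir_ix_i\ge(c/\ell)^\ell.$$
*Here $\alpha$ may vary along the path. The endpoints differ by at least $c_1/h$, both in entropy and in total variation distance between their sorted spectra.*

Fix an $s$-qubit algorithm that accepts or rejects after $n$ copies. Let $\mathcal F(\rho)$ be its acceptance probability on $V\rho V^\dagger$, averaged over a Haar unitary $V$. This is a polynomial in the entries of $\rho$ that is invariant under unitary conjugation. It is therefore invariant under all similarities, and is a symmetric polynomial in the eigenvalues.

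Let $F_i$ be its partial derivative in one eigenvalue of group $i$. Along the path,
$$\dot{\mathcal F}=\alpha\mathcal D,\qquad\text{where }\mathcal D=\sum_i\frac{F_i}{p_i}.$$

**Lemma 12 (Cycle Bound).** *Let $\rho$ be regular, $1\le s\le d^2/\log^{200}d$, and $d^2/\log^5d\le n\le\ell d^2$. With $\Lambda=\min\{\ell,\log(d^2/s)\}$,*
$$\mathcal D^2\le\frac sn\cdot\frac1{\prod_ir_ix_i}\Big(\frac{Cn}{\ell\Lambda}\Big)^\ell.$$

*Proof of Theorem 1.* We prove the bound in dimension $d+1$, which affects only the constants. Put
$$\ell=\lceil\log_2s\rceil+4,\quad\varepsilon_0=\frac{c_1}3,\quad h=\min\Big\{\ell^2,\frac{\varepsilon_0}\varepsilon\Big\},\quad n_0=\Big\lfloor\frac{c_2d^2h^2\Lambda}{\ell^4}\Big\rfloor,$$
where $c_2$ is a small constant. For large $d$, Lemma 12 applies with $n=n_0$. Together with Lemma 11, it gives
$$\dot{\mathcal F}^{\,2}\le\frac{sd^2}{n_0}\Big(\frac{C\ell^4n_0}{d^2h^2\Lambda}\Big)^\ell\le\frac{2^{\ell+1}\ell^4}{c_2}(Cc_2)^\ell\le\frac1{100}.$$
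So no $s$-qubit algorithm with at most $n_0$ copies distinguishes the Haar-rotated endpoints with advantage above $1/10$.

Let $\nu=\varepsilon h/\varepsilon_0\le1$, and replace each rotated endpoint $\rho$ by $\nu\rho\oplus(1-\nu)$. The resulting entropies differ by at least $3\varepsilon$. So do the spectra, because inserting a common entry preserves the $\ell_1$ distance between two sorted lists. An $\varepsilon$-estimator thus distinguishes the two cases with advantage at least $1/3$.

Each copy is $\rho$ with probability $\nu$, and a fixed pure state otherwise. Conditioned on the positions that carry $\rho$, the estimator is an $s$-qubit algorithm on those copies alone. If the estimator uses $n$ copies, then
$$\tfrac13\le\tfrac1{10}+\Pr(\mathrm{Bin}(n,\nu)>n_0)\le\tfrac1{10}+n\nu/n_0.$$
Hence $n\ge c\,d^2h\Lambda/(\varepsilon\ell^4)$. The theorem follows from $h\ge c\ell^2/(1+\varepsilon\ell^2)$ and $\ell=\Theta(\log s)$. ∎

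*Proof of Corollary 3.* For (i), note that $\log(d^2/s)\ge\frac\delta2\log s$. For (ii), the first term of (1) dominates. The bound of Theorem 1 exceeds that term by a factor of at least
$$c\,(\log d/\log s)^2\,\log\min\{s,d^2/s\}\ge c\log\log d,$$
which is unbounded. ∎

The rest of this section proves Lemma 12.

### 4.2 The Derivative as a Sum over Cycles

An *edge* is an ordered pair $e=(a,b)$ of distinct elements of $[d]$. A *rainbow cycle* is a directed cycle with exactly one vertex in each group. There are $N_c=(\ell-1)!\prod_ir_i$ of them.

Take a rainbow cycle $a_1,\dots,a_\ell$ and add $\sum_jz_j|a_j\rangle\langle a_{j+1}|$ to $\rho$, with indices modulo $\ell$. The affected $\ell\times\ell$ block has characteristic polynomial $\prod_i(x-x_i)-z_1\cdots z_\ell$. To first order, its $i$th root moves by $z_1\cdots z_\ell/p_i$. Therefore
$$\partial_{z_1}\cdots\partial_{z_\ell}\mathcal F\,\big|_{z=0}=\mathcal D\qquad\text{for every rainbow cycle.}\tag{6}$$

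For $e=(a,b)$, put $\lambda_e=\min\{\lambda_a,\lambda_b\}$ and $\Delta_e=\sqrt{\lambda_e}\,|a\rangle\langle b|$. For a sequence of $\ell$ edges, define
$$W(e_1\cdots e_\ell)=N_c^{-1}\prod_j\lambda_{e_j}^{-1/2}$$
if the edges, in some order, form a rainbow cycle. Set $W=0$ otherwise.

Position $j$ is a *valley* if $e_j$ shares no vertex with $e_1,\dots,e_{j-1}$. Position $1$ is always a valley. Write $W=\sum_{J\subseteq[\ell]}W_J$, where $W_J$ retains the sequences whose set of valleys is $J$.

**Lemma 13.** *If $|J|=v$, then $\displaystyle\|W_J\|_2^2\le\frac{\ell\,(160v)^\ell}{(\ell-1)!\,\prod_ir_ix_i}$.*

*Proof.* Fix a cycle and label its edges by their positions in the sequence. Valleys are the local minima of this labeling. A labeling with $v$ local minima consists of $2v$ monotone runs. It is determined by the edge labeled $1$ and an assignment of labels to runs, so there are at most $\ell(2v)^\ell$ such labelings.

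Each vertex supplies the minimum $\lambda_e$ for at most two edges. Hence $\prod_j\lambda_{e_j}\ge\prod_ix_{\lceil i/2\rceil}\ge80^{-\ell}\prod_ix_i$. Now sum over the $N_c$ cycles. ∎

Fix $J$ and the Haar unitary, and absorb the unitary into the channels $\Phi_t$. For a sequence $\beta$ of $\ell-j$ edges, define memory operators $g_j^t(\beta)$ as follows. Let $g_0^t(\beta)=W_J(\beta)\sigma_t$. For $j\ge1$, let $g_j^0=0$ and
$$g_j^t(\beta)=\Phi_t\Big(g_j^{t-1}(\beta)\otimes\rho+\sum_eg_{j-1}^{t-1}(e\beta)\otimes\Delta_e\Big).\tag{7}$$
Thus $g_j^t(\beta)$ is a sum over times $t_1<\dots<t_j\le t$ and edges $e_1,\dots,e_j$. Each term is $W_J(e_1\cdots e_j\beta)$ times the memory operator obtained by feeding in $\Delta_{e_i}$ at time $t_i$ and $\rho$ at all other times.

Let $\Gamma_J$ be the trace of $g_\ell^n$ against the accepting measurement operator. Averaging (6) over all cycles shows that $\mathcal D$ is the Haar average of $\sum_J\Gamma_J$.

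In either norm, put
$$Y_j(t)=\sum_\beta\|g_j^t(\beta)\|_{\sigma_t}^2.$$
Then $Y_0=\|W_J\|_2^2$, and $|\Gamma_J|^2\le Y_\ell(n)$ by Lemma 4.

The summands inside (7) occupy disjoint matrix entries of the fresh copy, so they are orthogonal. Moreover $\|g\otimes\rho\|=\|g\|$. Also $\|g\otimes\Delta_e\|\le\|g\|$, because $\mathsf m(\sigma_p\lambda_a,\sigma_q\lambda_b)\ge\lambda_e\,\mathsf m(\sigma_p,\sigma_q)$. Lemma 4 therefore gives, in both norms,
$$Y_j(t)\le Y_j(t-1)+Y_{j-1}(t-1).\tag{8}$$

### 4.3 The Cost of a Valley

The memory bound enters through the next lemma, which is proved in Appendix D. Let
$$\Delta_e^{(m)}=\sum_{t=1}^m\rho^{\otimes(t-1)}\otimes\Delta_e\otimes\rho^{\otimes(m-t)}.$$

**Lemma 14 (Compression Bound).** *Let $\rho$ be regular, $m\le\ell d^2$, and $1\le s\le d^2/4$. Let $\Phi$ be a channel from a memory and $m$ qudits to $s$ qubits. Let $\sigma$ be a memory state and $\sigma'=\Phi(\sigma\otimes\rho^{\otimes m})$.*

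*(a) In the A-norm, $\sum_e\|\Phi(\sigma\otimes\Delta_e^{(m)})\|_{\sigma'}^2\le C\ell^5d^2s$.*

*(b) In the G-norm, $\sum_e\|\Phi(g\otimes\Delta_e^{(m)})\|_{\sigma'}^2\le C\ell^5d^3\sqrt s\,\|g\|_\sigma^2$ for every $g$.*

The following lemma says that the past gives little indication of which edge will occur at a valley.

**Lemma 15.** *If $j\in J$, then for any time $u$ and any linear maps $\mathcal L_e$ into a Hilbert space,*
$$\sum_\beta\Big\|\sum_e\mathcal L_e\,g_{j-1}^u(e\beta)\Big\|^2\le\frac{16\ell^8}{d^2}\sum_{\beta'}\sum_e\|\mathcal L_e\,g_{j-1}^u(\beta')\|^2.$$

*Proof.* If $g_{j-1}^u(e\beta)\ne0$, both endpoints of $e$ occur in $\beta$. So at most $\ell^2$ edges contribute for each $\beta$. By Cauchy–Schwarz, the left side is at most $\ell^2\sum_{e,\beta}\|\mathcal L_eg_{j-1}^u(e\beta)\|^2$.

Let $e=(a,b)$ join two distinct groups. Let $e'=(a',b')$, with $a'$ in the group of $a$ and $b'$ in the group of $b$. Apply the transpositions $(a\,a')$ and $(b\,b')$ to $\beta$, obtaining $\tilde\beta$. Edges preceding a valley avoid both of its groups, so $g_{j-1}^u(e\beta)=g_{j-1}^u(e'\tilde\beta)$. The map $\beta\mapsto\tilde\beta$ is a bijection. Averaging over the at least $(d/4\ell^3)^2$ choices of $e'$ proves the lemma. ∎

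*Proof of Lemma 12.* Put $v=|J|$ and $q=s/d^2\le\log^{-200}d$.

**The first valley.** Use the A-norm. We have $g_1^t(\beta)=\sum_e\Phi(g_0^0(e\beta)\otimes\Delta_e^{(t)})$, where $\Phi$ is the composition of the first $t$ steps. Lemmas 15 and 14(a) give $Y_1(t)\le C\ell^{13}sY_0$ for all $t\le n$. Iterating (8),
$$|\Gamma_J|^2\le C\ell^{14}\,\frac sn\cdot\frac{n^\ell}{\ell!}\,Y_0.\tag{9}$$

**Later valleys.** Use the G-norm, and let $\bar Y_j(t)=\max_{u\le t}Y_j(u)$. Let $j\ge2$ be a valley. Cut $\{1,\dots,t\}$ into at most $L=\lceil q^{-1/9}\rceil$ blocks, each of length at most $m=\lceil n/L\rceil\le2nq^{1/9}$. Split $g_j^t$ according to whether $t_{j-1}$ and $t_j$ lie in the same block.

For the same-block part, apply the argument for (8) twice: once to sum over $t_j$, and once to sum over $t_{j-1}$ within the block of $t_j$. The squared norm of this part, summed over $\beta$, is at most $nm\bar Y_{j-2}(t)$.

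For the remaining part, fix the block $(u,u']$ containing $t_j$, and let $\Phi$ be the composition of its steps. The contribution of this block at time $u'$ is
$$\sum_e\Phi\big(g_{j-1}^u(e\beta)\otimes\Delta_e^{(u'-u)}\big).$$
By Lemmas 15 and 14(b), its squared norm summed over $\beta$ is at most
$$C\ell^{13}d\sqrt s\;Y_{j-1}(u)\le q^{1/3}n\,Y_{j-1}(u).$$
Here we used $n\ge d^2/\log^5d$ and the bound on $q$. Later steps do not increase the norm. The triangle inequality, over the blocks and then over the two parts, gives
$$Y_j(t)\le8q^{1/9}n\,\bar Y_{j-1}(t)+4q^{1/9}n^2\,\bar Y_{j-2}(t).\tag{10}$$

Let $b_j=\max_{0\le t\le n}j!\,Y_j(t)/(n+t)^j$. Summing (8) shows that $b_j\le b_{j-1}$ for every $j$. At a valley $j\ge2$, (10) gives
$$b_j\le12\ell^2q^{1/9}b_{j-2}\le q^{1/10}b_{j-2}.$$
Among the valleys $j\ge2$ we can choose at least $(v-1)/2$, no two of them consecutive. Therefore
$$|\Gamma_J|^2\le q^{(v-1)/20}\,\frac{(2n)^\ell}{\ell!}\,Y_0.\tag{11}$$

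**Summation.** Use (9) for $v\le21$. For $v>21$, use (11) and $q\le\ell s/n$. With Lemma 13, both cases give
$$|\Gamma_J|^2\le\frac sn\cdot\frac{(Cn)^\ell}{\ell!^2\,\prod_ir_ix_i}\cdot v^\ell q^{(v-21)_+/20}.$$
The last factor is at most $42^\ell$ if $v\le42$. Otherwise it is at most $v^\ell q^{v/40}\le(40\ell/\log(1/q))^\ell$. In both cases it is at most $(42\ell/\Lambda)^\ell$. There are at most $2^\ell$ sets $J$, and $\ell!\ge(\ell/e)^\ell$. The lemma follows. ∎

## 5 Open Problems

For distributions, small error forces $\Omega(k/(s\varepsilon^2))$ samples [3]. Theorem 1 has no corresponding term.

- Are $\tilde\Omega(d^2/(s\varepsilon^2))$ copies necessary? This would show that Algorithm 1 is nearly optimal in $\varepsilon$ as well as in $d$.

Our model charges for classical bits, and our bounds diverge for nearly quadratic memory.

- Does Theorem 1 hold when classical memory is free?
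- What is the exact trade-off for $s=d^{2-o(1)}$?

## A Proof of Lemma 9: Interference Bound

For $x\in\{0,1\}^w$, let $\psi_x^t$ be the purified state of the probe qudits and the first $t$ copies when the controls equal $x$. Step $t$ applies the ordered product of the unitaries $I-x_i\zeta_i\Pi_i$. Here $\zeta_i=1-z_i$ while probe $i$ is active, and $\zeta_i=0$ afterwards. Note that $|\zeta_i|^2=\zeta_i+\bar\zeta_i\le4$. Define
$$\pi_i(x,t)=|\zeta_i|^2\langle\psi_x^{t-1}|\bar\rho_i|\psi_x^{t-1}\rangle,\qquad P(x,t)=\sum_i\pi_i(x,t),$$
where $\bar\rho_i$ is $\bar\rho$ acting on probe $i$.

**One step.** Let $M=\bigotimes_iM_i$, where each $M_i$ is a function of $\bar\rho$ of norm at most one. We claim that
$$\langle\psi_{x'}^t|M|\psi_x^t\rangle=\Big\langle\psi_{x'}^{t-1}\Big|M+\sum_iD_i\Big|\psi_x^{t-1}\Big\rangle+O\Big(\frac w{d^2}\big(P(x,t)+P(x',t)\big)\Big),\tag{12}$$
where $D_i$ is $M$ with its factor $M_i$ replaced by
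$$-(x_i\zeta_i+x_i'\bar\zeta_i)\frac{\bar\rho M_i}d+x_ix_i'|\zeta_i|^2\,\mathrm{tr}(M_i)\frac{\bar\rho}{d^2}.$$

To see this, expand both products of unitaries into words in the $\Pi_i$ surrounding $M$. The empty word gives $M$. The words involving only the index $i$ give $D_i$, because $\Pi_iM_i\Pi_i=\mathrm{tr}(M_i)\Pi_i/d$.

Consider any other word, with $l\ge2$ projectors. Since $M$ commutes with every $\bar\rho_i$, its two outermost projectors and their coefficients contribute at most $\sqrt{\pi_i(x',t)\pi_j(x,t)}/d$. Summed over $i$ and $j$, this is at most $w\sqrt{P(x',t)P(x,t)}/d$. Each interior projector contributes a coefficient of modulus at most $2$ and at most $w$ choices of index.

Each adjacent pair of distinct indices contributes a factor $1/d$, since $\|\Pi_i\Pi_j\|=1/d$ and $\|\Pi_iM\Pi_j\|\le1/d$. Only the pair straddling $M$ can have equal indices. In that case $l\ge3$, and there is one fewer index to choose. The total is at most
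$$\frac w{d^2}\sqrt{P(x',t)P(x,t)}\ \sum_{l\ge2}C\,l\,(2w/d)^{l-2},$$
which proves (12).

**Total activity.** Let $Q$ project onto the eigenvalues of $\bar\rho$ above $4/d$. Then $\mathrm{tr}\,Q\le d/4$ and $\bar\rho Q\succeq\bar\rho-4I/d$. Apply (12) with $x'=x$ and $M=Q_i$. The expectation of $Q_i$ increases at step $t$ by at most
$$-\frac{3\pi_i(x,t)}{4d}+\frac{16}{d^2}+O\Big(\frac{wP(x,t)}{d^2}\Big).$$
This also holds when $x_i=0$, since probe $i$ then stays maximally mixed and $\pi_i\le4/d$.

Sum over $i$ and $t$. Since $w^2\le cd$ and $0\preceq\sum_iQ_i\preceq wI$, we obtain
$$\sum_tP(x,t)\le2wd+32wn/d.\tag{13}$$

**Outcomes.** Let $x$ and $x'$ differ in one or two coordinates. Where they agree, take $M_i=I$, so that $D_i=0$. Where they differ, $D_i$ multiplies $M_i$ by $-\zeta_i\bar\rho/d$ or by its adjoint.

Start from $M=I$ at time $n$ and apply (12) backwards. At each step, multiply the factors at the differing coordinates by $I-\zeta_i\bar\rho/d$ or its adjoint. With two differing coordinates this introduces a cross term of size at most $\sqrt{\pi_i(x',t)\pi_j(x,t)}/d^2$, which the error in (12) absorbs.

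By (13), $\langle\psi_{x'}^n|\psi_x^n\rangle$ is within $O(w^2(1/d+n/d^3))$ of the product of the corresponding values (2) or their conjugates. That product is its value for independent streams. Finally, $\mathbb EX_i$ and $\mathbb EX_iX_j$ are averages of these inner products multiplied by unit phases. ∎

## B Proof of Lemma 10: Covariance Bound

Let $\tau=\bigoplus_T\Pr(T)\rho^{\otimes T}$ be the state of the shared stream. In this appendix, write $\|M\|_2^2=\mathrm{tr}(\tau M^\dagger M)$. Gates that share neither a probe nor a copy commute. We may therefore let probe 1 process the whole stream, then probe 2, and so on.

**Stationarity.** A probe has Kraus operators $K_\pm=(I\pm e^{i\varphi}\mathcal U)/2$. The unitary $\mathcal U$ is a linear combination of permutations of the probe's qudit, its private copies, and the stream. It therefore commutes with tensor powers of $\rho$. Moreover,
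$$K_\pm K_\pm^\dagger=K_\pm^\dagger K_\pm=\tfrac12\big(I\pm\mathrm{Re}(e^{i\varphi}\mathcal U)\big).$$

Let $\mathcal C$ be the channel that a probe induces on the stream, averaged over its parameters. Let $\mathcal Z$ be the same map with each outcome multiplied by its report. These facts give
$$\mathcal C(\tau)=\tau,\qquad\mathcal Z^*(I)=M,\qquad\mathcal Z(\tau)=M\tau,$$
where $M$ is the Hermitian part of
$$\hat M=\sum_a\lambda_ae^{-d\lambda_a^2/2}\,\mathbb E_{u,\gamma}\big[\chi(\gamma)M_a(\theta)\big],\qquad M_a(\theta)=\langle a|\prod_{t\le T}(I+i\theta\,\mathsf{SWAP}_t)|a\rangle.$$
Here $|a\rangle$ is an eigenvector of $\rho$ in the probe's qudit.

So every probe sees the state $\tau$, as in Burke's theorem for queues, and its report has mean $\bar K$. With $M_0=M-\bar KI$, the covariance of reports $i<j$ is $\mathrm{tr}\big(M_0\,\mathcal C^{j-i-1}(M_0\tau)\big)$. By the Kadison–Schwarz inequality, $\mathcal C^*$ contracts $\|\cdot\|_2$. The covariance is therefore at most $\|M_0\|_2^2$. Since $\hat M$ commutes with $\tau$, this is at most $\|\hat M-\bar KI\|_2^2$.

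**Orthogonality.** Expand $M_a(\theta)$ as a sum over paths $a=a_0,a_1,\dots,a_T=a$ of the operators
$$\bigotimes_t\big(\delta_{a_{t-1}a_t}I+i\theta|a_{t-1}\rangle\langle a_t|\big).$$
Let $b\ne a$, and evaluate $\mathrm{tr}(\rho^{\otimes T}M_b(\theta')^\dagger M_a(\theta))$ one copy at a time. When the two current labels differ, the $\theta\theta'$ term vanishes, and the other terms force both labels to stay fixed. The trace is thus $(1+i\theta\lambda_a-i\theta'\lambda_b)^T$.

Its Poisson average is $e^{in\theta\lambda_a}e^{-in\theta'\lambda_b}$, which is the product of the means. Hence the summands of $\hat M$ are uncorrelated. By (5),
$$\|\hat M-\bar KI\|_2^2\le2B^2\sum_a\lambda_a^2e^{-d\lambda_a^2}\le2B^2\max_{\lambda\ge0}\lambda e^{-d\lambda^2}\le\frac{B^2}{\sqrt d}.\qquad∎$$

## C Proof of Lemma 11: Hard Path

Let $r_i=\lceil\frac d4(i^{-4}+h\ell^{-3})\rceil$ for $i\ge2$, and let $r_1=d-\sum_{i\ge2}r_i\ge d/2$. Start from
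$$y(0)=\big(\tfrac14,\tfrac12,\tfrac34,1,4,9,\dots,(\ell-3)^2\big)$$
and follow the differential equation
$$r_i\dot y_i=d\,y_i\,\beta_i,\qquad\beta_i=\prod_{j\ne i}\frac{y_j}{y_i-y_j}.$$

**The path exists.** We claim that $|\beta_i|\le Ci^{-6}$ throughout the box $\max_j|y_j-y_j(0)|\le1/10$. At $y(0)$, let $y_i=m^2$ with $1\le m\le M=\ell-3$. The other integer squares contribute
$$\prod_{j\le M,\ j\ne m}\frac{j^2}{|m^2-j^2|}=\frac{2\,M!^2}{(M-m)!\,(M+m)!}\le2,$$
and the three small nodes contribute $O(m^{-6})$. For $i\le3$, the product is bounded because $\sum_j1/y_j\le C$.

Within the box, $|\beta_i|$ grows by a factor of at most
$$\exp\Big(C\sum_j\frac1{y_j(0)}+C\sum_{j\ne i}\frac1{|y_i(0)-y_j(0)|}\Big)\le C.$$
This proves the claim. Since $r_i\ge d\,i^{-4}/4$ and $y_i\le i^2$, it gives $|\dot y_i|\le C$. The solution therefore stays in the box for an absolute constant time $\tau_0\in(0,1]$, which we take as the duration of the path.

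**Parameters.** We have $\sum_i\prod_{j\ne i}(y_i-y_j)^{-1}=0$, so $Z=\sum_ir_iy_i$ is constant. It satisfies $Z=\Theta(dh)$. Put $x_i=y_i/Z$. In the box, $i^2/20\le y_i\le i^2$, so these states are regular.

The differential equation becomes $r_i\dot x_i=\alpha/p_i$, with $\alpha=d\prod_jx_j\le d(\ell^2/Z)^\ell$. Also $r_ix_i\ge c\,i^2/\ell^3$, which gives $\prod_ir_ix_i\ge(c/\ell)^\ell$.

**Separation.** The quantity $\beta_1$ has constant sign and $|\beta_1|\ge1$. Hence $r_1|\dot x_1|\ge dx_1\ge c/h$, which separates the spectra.

For the entropy, partial fractions give
$$\dot S=-\alpha\sum_i\frac{\log x_i}{p_i}=(-1)^{\ell-1}\,d\int_0^\infty\frac{du}{\prod_i(1+u/x_i)}.$$
This has constant sign. Using $1+t\le e^t$, its modulus is at least $d/\sum_ix_i^{-1}\ge c/h$. Integrating over $[0,\tau_0]$ completes the proof. ∎

## D Proof of Lemma 14: Compression Bound

### D.1 A Gaussian Representation

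We first represent perturbations of the maximally mixed state by classical Gaussian variables. For a matrix $Y$, let $\pi(Y)$ be the sum over $t\le m$ of $Y$ acting on the $t$th qudit. We normalize the Gaussian unitary ensemble (GUE) by $\mathbb E|G_{ab}|^2=1$.

**Lemma 16.** *There are jointly distributed random variables $\omega,G,\Theta$ such that $\omega$ is an $m$-qudit state, $G$ is a $d\times d$ GUE matrix, $\Theta>0$ is independent of $G$, and*
$$\mathbb E\Theta^2\le Cd\lceil m/d^2\rceil,\qquad\mathbb E\omega=(I/d)^{\otimes m},\qquad\mathbb E[\Theta\,\mathrm{tr}(YG)\,\omega]=\pi(Y)(I/d)^{\otimes m}$$
*for every traceless $Y$.*

*Proof.* It suffices to treat $m\le d^2$. For larger $m$, combine independent blocks by setting $\omega=\bigotimes_i\omega_i$, $\Theta^2=\sum_i\Theta_i^2$ and $G=\sum_i\Theta_iG_i/\Theta$.

*The state.* Decompose $(\mathbb C^d)^{\otimes m}$ into orthogonal irreducible subspaces for $U(d)$. Choose one with probability proportional to its dimension. Let $\mu$ be its highest weight and $\psi$ a unit highest weight vector. With $E_{ij}=|i\rangle\langle j|$, we have $\pi(E_{ii})\psi=\mu_i\psi$, and $\pi(E_{ij})\psi=0$ for $i<j$.

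For an independent Haar unitary $V$, put $\omega=V^{\otimes m}\psi\psi^\dagger V^{\dagger\otimes m}$. Schur's lemma gives $\mathbb E\omega=(I/d)^{\otimes m}$.

*Integration by parts.* Let $y=V^\dagger YV$. Let $\partial_Z$ denote differentiation along $V\mapsto Ve^{tZ}$, extended complex-linearly in $Z$. For $i>j$ we have $\psi^\dagger\pi(E_{ij})=0$, so $\pi(E_{ij})\psi\psi^\dagger=[\pi(E_{ij}),\psi\psi^\dagger]$. Therefore
$$\pi(Y)\,\omega=\sum_i\mu_iy_{ii}\,\omega+\sum_{i>j}y_{ij}\,\partial_{E_{ij}}\omega.$$
Also $\partial_{E_{ij}}y_{ij}=y_{ii}-y_{jj}$. Integrating by parts against Haar measure, and using $\mathrm{tr}\,y=0$, we get
$$\pi(Y)(I/d)^{\otimes m}=\mathbb E\big[\mathrm{tr}\big(YV\mathrm{diag}(\nu)V^\dagger\big)\,\omega\big],\qquad\nu_i=\mu_i-\frac md+d+1-2i.\tag{14}$$
This is an instance of Tuynman's formula [25]. A similar shift appears in [26].

*Coupling with a Gaussian.* The vector $\nu$ is decreasing, has sum zero, and satisfies $|\nu_i|\le\mu_1+d$. Its $j$th partial sum is thus at most $(\mu_1+d)\min\{j,d-j\}$.

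Let $\mathbf g$ be an independent GUE spectrum in decreasing order. The partial sums of $\mathbb E\mathbf g$ are concave in $j$ and vanish at $0$ and $d$. By the semicircle law, the partial sum at $\lfloor d/2\rfloor$ is at least $cd^{3/2}$. They are therefore at least $c\sqrt d\min\{j,d-j\}$.

It follows that $\Theta\,\mathbb E\mathbf g$ majorizes $\nu$, for $\Theta=C(\mu_1+d)/\sqrt d$. By the theorems of Hardy–Littlewood–Pólya and Birkhoff, there is a random permutation $\varsigma$, with law depending only on $\mu$, such that $\nu=\Theta\,\mathbb E[\varsigma\mathbf g\mid\mu]$.

Put $G=V\mathrm{diag}(\varsigma\mathbf g)V^\dagger$. Given the subspace and $\varsigma$, the matrix $G$ is GUE, so it is independent of $\Theta$. Given the subspace and $V$, the mean of $\Theta G$ is $V\mathrm{diag}(\nu)V^\dagger$. So (14) is the required identity.

*The size of $\Theta$.* By the RSK correspondence, $\mu_1$ is distributed as the length of the longest weakly increasing subsequence of a uniform word in $[d]^m$; see [17]. For $j\ge d$, a union bound gives
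$$\Pr(\mu_1\ge j)\le\binom mj\binom{d+j-1}jd^{-j}\le(2e^2d/j)^j.$$
Hence $\mathbb E\mu_1^2\le Cd^2$, and $\mathbb E\Theta^2\le Cd$. ∎

We now transfer this representation to $\rho$. The channel
$$\mathcal N(Y)=d\lambda_{\min}Y+\mathrm{tr}(Y)(\rho-\lambda_{\min}I)$$
sends $I/d$ to $\rho$, and sends $E_{ab}/d$ to $\lambda_{\min}E_{ab}$ for $a\ne b$. With $\tilde\omega=\mathcal N^{\otimes m}(\omega)$, we have $\mathbb E\tilde\omega=\rho^{\otimes m}$ and
$$\Delta_e^{(m)}=\frac{\sqrt{\lambda_e}}{\lambda_{\min}}\,\mathbb E[\Theta\,G_{ba}\,\tilde\omega]\qquad\text{for }e=(a,b).$$
Regularity gives $\lambda_e/\lambda_{\min}^2\le400\ell^4d$. Also $\mathbb E\Theta^2\le C\ell d$.

The off-diagonal entries of $G$ are a unitary transform of $D=d(d-1)$ independent real standard Gaussians $\gamma_i$. Define
$$\mathcal I(g)=\sum_{i=1}^D\big\|\mathbb E[\Theta\gamma_i\,\Phi(g\otimes\tilde\omega)]\big\|_{\sigma'}^2.$$
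It remains to prove that $\mathcal I(\sigma)\le2s\,\mathbb E\Theta^2$ in the A-norm, and that $\mathcal I(g)\le20\sqrt{sD}\,\mathbb E\Theta^2\,\|g\|_\sigma^2$ in the G-norm.

### D.2 The A-norm Bound

Let $\omega'=\Phi(\sigma\otimes\tilde\omega)$, so that $\mathbb E\omega'=\sigma'$. Let $Y_i=\mathbb E[\Theta\gamma_i\omega']$, and let the Hermitian matrix $L_i$ solve $\frac12(\sigma'L_i+L_i\sigma')=Y_i$. Then
$$\mathcal I(\sigma)=\sum_i\mathrm{tr}(L_iY_i)=\sum_i\mathrm{tr}(\sigma'L_i^2).$$
Every Hermitian $M$ satisfies $\mathrm{tr}(\omega'M)\le\log\mathrm{tr}\,e^M$. Condition on $\Theta$, and apply Jensen's inequality and Lemma 5 with $A_i=L_i/\Theta$. This gives
$$\mathbb E\Big[\mathrm{tr}\Big(\omega'\Big(\frac1\Theta\sum_i\gamma_iL_i-\frac1{2\Theta^2}\sum_iL_i^2\Big)\Big)\ \Big|\ \Theta\Big]\le s.$$
Multiply by $\Theta^2$ and average. The result is $\mathcal I(\sigma)-\frac12\mathcal I(\sigma)\le s\,\mathbb E\Theta^2$, which proves (a).

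### D.3 The G-norm Bound

First suppose that $g\succeq0$ and $\|g\|_\sigma=1$. For square-integrable random variables $f$, define
$$\mathcal Tf=\Phi\big(g\otimes\mathbb E[f\tilde\omega]\big).$$
Lemma 4, applied to the channel that prepares $\tilde\omega$, gives $\|\mathbb E[f\tilde\omega]\|_{\rho^{\otimes m}}\le\|f\|_2$. This holds first for simple $f$, and then in general by approximation. Multiplicativity of the G-norm and Lemma 4 now show that $\mathcal T$ is a contraction. Its rank is at most $4^s$.

In what follows, primes on random variables denote an independent copy. The operator $\mathcal T^*\mathcal T$ has kernel
$$\mathcal K=\mathrm{tr}\big(\Phi(g\otimes\tilde\omega)\,\sigma'^{-1/2}\,\Phi(g\otimes\tilde\omega')\,\sigma'^{-1/2}\big).$$
This kernel is nonnegative because $g\succeq0$. The norm and rank bounds give $\mathbb E\mathcal K^2\le4^s$ and $\mathbb E[\mathcal K\Theta\Theta']=\|\mathcal T\Theta\|^2\le\mathbb E\Theta^2$.

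For any $x\ge0$, Cauchy–Schwarz and the independence of $\Theta$ and $\gamma$ yield
$$\mathcal I(g)=\mathbb E\big[\mathcal K\,\Theta\Theta'\langle\gamma,\gamma'\rangle\big]\le\mathbb E\Theta^2\cdot\Big(x+2^s\big\|(\langle\gamma,\gamma'\rangle-x)_+\big\|_2\Big).$$
Take $x=3\sqrt{sD}$ and $\theta=\sqrt{s/D}$, so that $\theta^2\le1/2$. Then
$$\mathbb Ee^{\theta\langle\gamma,\gamma'\rangle}=(1-\theta^2)^{-D/2}\le e^s.$$
Since $y_+\le(2/\theta)e^{\theta y/2}$, the $L^2$ norm above is at most $2\sqrt{D/s}\;e^{-s}$. Hence $\mathcal I(g)\le5\sqrt{sD}\,\mathbb E\Theta^2$.

For general $g$, split the Hermitian and anti-Hermitian parts of $\sigma^{-1/4}g\sigma^{-1/4}$ into their positive and negative parts. This writes $g=g_1-g_2+i(g_3-g_4)$, with $g_j\succeq0$ and $\sum_j\|g_j\|_\sigma^2=\|g\|_\sigma^2$. Then $\mathcal I(g)\le4\sum_j\mathcal I(g_j)$, which proves (b). ∎
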